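# NP-Hardness of Coloring 2-Colorable 3-Uniform Hypergraphs with Polylogarithmically Many Colors

Claude

*Autonomous unpublished manuscript*

## Abstract

A coloring of a hypergraph is *proper* if no hyperedge is monochromatic.

We prove that, for every $\epsilon>0$, it is **NP**-hard to properly color a 2-colorable 3-uniform hypergraph on $N$ vertices with $(\log N)^{1/2-\epsilon}$ colors. Under $\mathbf P\ne\mathbf{NP}$, hardness was previously known only for a constant number of colors (Dinur, Regev and Smyth, Combinatorica 2005). Our result answers a question of Bhangale, Krishna Priya and Rubin-Toles (2026). It also improves their bound of $(\log N)^{1/4}$, which requires that **NP** has no randomized quasi-polynomial time algorithms.

We also give a reduction with an almost linear number of vertices. Under the Exponential Time Hypothesis, it rules out coloring such hypergraphs with $(\log N)^{\alpha}$ colors in time $2^{N^{1-\eta}}$, for some $\alpha>0$ and every $\eta>0$.

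The proofs start from ordinary Label Cover and use no multi-layered PCP. They rest on a combinatorial theorem about unions of intervals, which we derive from the Borsuk–Ulam theorem.

## 1 Introduction

A hypergraph is *$k$-uniform* if each of its hyperedges has exactly $k$ vertices. It is *$c$-colorable* if its vertices can be given $c$ colors so that every hyperedge sees at least two of them.

Deciding 2-colorability is easy for graphs and **NP**-complete already for $k=3$ [Lov73]. It is therefore natural to ask how many colors an efficient algorithm needs when a 2-coloring is promised to exist. For $k=3$, semidefinite programming gives a coloring with $\widetilde O(N^{1/5})$ colors [KNS01]. Lower bounds are usually stated for the following decision problem.

**Definition 1.1** ($\mathrm{Coloring}(k,c)$). The input is a $k$-uniform hypergraph $H$ on $N$ vertices, and $c=c(N)$. The task is to tell apart two cases.

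- **Yes:** $H$ is 2-colorable.
- **No:** $H$ is not $c$-colorable.

An algorithm that colors 2-colorable hypergraphs with $c$ colors solves this problem. The case $k=3$ is the basic one, since it reduces to every larger $k$. It is also the case in which the known hardness results are weakest.

### 1.1 Related work

Guruswami, Håstad and Sudan [GHS02] showed that $\mathrm{Coloring}(4,c)$ is **NP**-hard for every constant $c$. Bhangale [Bha18] extended this to $c=(\log N)^{\delta}$ for a small constant $\delta>0$. For larger uniformity, quasi-polynomial time reductions reach $c=2^{(\log N)^{\Omega(1)}}$. This was shown by Khot and Saket [KS17] for $k=12$ and by Varma [Var16] for $k=8$.

For $k=3$, Dinur, Regev and Smyth [DRS05] proved **NP**-hardness for every constant $c$, and quasi-**NP**-hardness for $c=\Omega((\log\log N)^{1/3})$. Their proof combines the chromatic number of Kneser graphs [Lov78] with a multi-layered version of Label Cover. It was recast algebraically in [BBKO21] and simplified by Wrochna [Wro22], and both versions keep the layers.

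Recently, Bhangale, Krishna Priya and Rubin-Toles [BKR26] raised the number of colors to $\Omega((\log N)^{1/4})$ assuming $\mathbf{NP}\not\subseteq\mathbf{BPTIME}(2^{\mathrm{polylog}\,n})$. They obtain $\Omega((\log N)^{1/8})$ under the corresponding deterministic assumption. They point out that constant $c$ remains the best result under $\mathbf P\ne\mathbf{NP}$, and they ask for an improvement.

The layers are the obstacle. All of these reductions need more layers than colors, and an instance with $\ell$ layers has size $n^{\Omega(\ell)}$. They therefore take superpolynomial time as soon as $c$ is unbounded.

### 1.2 Our Results

Our main result gives polylogarithmic hardness under $\mathbf P\neq\mathbf{NP}$.

**Theorem 1.2.** *For every $k\ge3$ and every $\epsilon\in(0,1/2)$, $\mathrm{Coloring}(k,(\log N)^{1/2-\epsilon})$ is **NP**-hard under deterministic polynomial time reductions.*

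For a smaller power of $\log N$, the number of vertices can be made almost linear. This gives a nearly tight bound on the running time under the Exponential Time Hypothesis (ETH).

**Theorem 1.3.** *There is an absolute constant $\alpha>0$ with the following property. Assuming ETH, for every $k\geq3$ and $\eta>0$, no algorithm solves $\mathrm{Coloring}(k,(\log N)^{\alpha})$ in time $2^{O(N^{1-\eta})}$.*

Both theorems follow from a single reduction. Label Cover and its value $\mathrm{val}$ are defined in Section 2.

**Theorem 1.4.** *Fix $k\ge3$. Given an integer $c\ge2$ and a Label Cover instance $\mathcal L$ with edge set $E$ and $R$ labels, one can construct a $k$-uniform hypergraph $H$ with at most $kc\,|E|\,R^{98c^2}$ vertices, in time polynomial in this bound, such that:*

1. *if $\mathrm{val}(\mathcal L)=1$, then $H$ is 2-colorable;*
2. *if $H$ is $c$-colorable, then $\mathrm{val}(\mathcal L)\ge 1/(72c^5)$.*

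The soundness required of Label Cover is only polynomially small in $c$. In [DRS05, BKR26] it is exponentially small.

### 1.3 Overview of Proof Ideas

We first recall the hyperedges of [DRS05]. Each Label Cover variable is replaced by a cloud of sets of labels. In the intended coloring, the color of a set records whether it contains the correct label. A hyperedge consists of two disjoint sets $X,X'$ from the cloud of a variable $u$ and a set $Y$ from the cloud of a neighbor $v$. The set $Y$ must contain the projections of all labels missed by $X\cup X'$.

For topological reasons, any $c$-coloring of the cloud of $u$ has a monochromatic disjoint pair that misses only $O(c)$ labels. The missed labels are the candidate labels for $u$. The difficulty is that the cloud of $v$ need not use the color of this pair at all. Indeed, for bipartite Label Cover one can color each side with its own color. Layers were introduced to force a color to repeat.

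We instead put clouds on the left side only. The third set $Y$ comes from the cloud of another left variable $u'$ that shares the neighbor $v$ with $u$. It must contain *every* label of $u'$ whose projection to $v$ equals that of a missed label. This can be a very large set of labels, so the density argument of [DRS05] no longer applies.

We replace that argument as follows. Call a color *blocked* at $v$ if the monochromatic pairs of that color, taken over all neighbors of $v$, yield many pairwise disjoint sets of projected labels. Each such set lifts to a *block* of labels of $u'$, and no set containing the block can have that color. We then search for a monochromatic pair only among sets that contain a block of every blocked color. The color of the pair we find is not blocked. For such a color, the projected sets have a small hitting set, which supplies the candidate labels for $v$.

The main step is to show that the restricted search succeeds. We must move continuously from sets to their complements while changing only a few labels at a time. Throughout, one block of each blocked color must stay inside the set. We do this by cutting the unit interval into $c$ signed pieces. The same cuts govern the labels outside the blocks and the choice of blocks to keep. At any moment only $O(c)$ blocks are in use, so every set that occurs is a union of $O(c^2)$ intervals in a suitable order. Keeping only such sets makes the reduction small.

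Several ingredients are borrowed:

- Decoding a monochromatic pair to its missed labels is due to [DRS05].
- Shrinking the clouds to sets with few alternations plays the role of Schrijver graphs in [Bha18].
- Ruling out colors by disjoint families of small sets before applying a topological theorem is close to the argument of [Wro22].
- The description of the sphere by signed pieces comes from [HR65, AW86].
- The covering argument follows the proofs of Kneser's conjecture in [Bár78, Gre02].

### 1.4 Organization

Section 2 states the results on Label Cover and the form of the Borsuk–Ulam theorem that we use. Section 3 introduces the gadget and proves the combinatorial theorem about it. Section 4 gives the reduction and proves Theorems 1.2–1.4. Section 5 lists open questions. Appendix A contains the routine step that makes the hypergraph exactly $k$-uniform.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$, and logarithms are to base 2. An *interval* of a linearly ordered set is a set of consecutive elements, possibly empty. The empty set is disjoint from every set, including itself.

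### 2.1 Label Cover

**Definition 2.1** (Label Cover). An instance $\mathcal L$ consists of a bipartite multigraph $(U,V,E)$, a label set $[R]$ with $R\ge2$, and a map $\pi_e:[R]\to[R]$ for each edge $e\in E$. A labeling $A:U\cup V\to[R]$ *satisfies* the edge $e=(u,v)$, where $u\in U$ and $v\in V$, if $\pi_e(A(u))=A(v)$. The value $\mathrm{val}(\mathcal L)$ is the largest fraction of edges satisfied by a labeling.

We use the two-query PCP of Moshkovitz and Raz in the following form.

**Theorem 2.2** ([MR10]). *There is a constant $a\ge1$ such that the following holds for every efficiently computable $\delta=\delta(n)$ with $(\log n)^{-1/a}\le\delta\le1/2$. A 3SAT formula of size $n$ can be mapped in polynomial time to a Label Cover instance with $|E|\le n^{1+o(1)}$ and $\log R\le\delta^{-a}$. The instance has value 1 if the formula is satisfiable, and value at most $\delta$ otherwise.*

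The $r$-fold product $\mathcal L^{\otimes r}$ has edge set $E^r$, label set $[R]^r$ and coordinatewise maps. It has value 1 if $\mathcal L$ does. We need the parallel repetition bound of Dinur and Steurer.

**Theorem 2.3** ([DS14]). *If $\mathrm{val}(\mathcal L)\le\delta$, then $\mathrm{val}(\mathcal L^{\otimes r})\le(4\delta)^{r/4}$.*

**Corollary 2.4.** *Fix $\epsilon\in(0,1)$. For large $n$, a 3SAT formula of size $n$ can be mapped in polynomial time to a Label Cover instance with $|E|\le n^{O(1)}$ and $\log R=O((\log n)^{\epsilon})$. The instance has value 1 if the formula is satisfiable, and value at most $(\log n)^{-3}$ otherwise.*

*Proof.* Apply Theorem 2.2 with $\delta=(\log n)^{-\epsilon/a}$, and take the $r$-fold product with $r=\lceil16a/\epsilon\rceil$. For an unsatisfiable formula, the value is at most $4^{r/4}(\log n)^{-4}$. ∎

### 2.2 A Covering Theorem

The only topological input is the Borsuk–Ulam theorem in its version for open covers. See [Mat03, Theorem 2.1.1].

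**Theorem 2.5** (Lusternik–Schnirelmann). *If the sphere $S^{c-1}$ is covered by $c$ open sets, then one of them contains a pair of antipodal points.*

## 3 The Interval Gadget

Fix $c\ge2$, and set
$$t=6c,\qquad K=49c^2 .$$

**Definition 3.1** (The gadget). For a linear order $\prec$ on $[R]$, let $\mathcal I(\prec)$ be the family of subsets of $[R]$ that are unions of at most $K$ intervals of $\prec$. Two members $X,X'$ form a *tight pair* if $X\cap X'=\emptyset$ and $|[R]\setminus(X\cup X')|\le t$.

There are at most $R^2$ intervals, so $|\mathcal I(\prec)|\le R^{2K}=R^{98c^2}$.

Our combinatorial theorem says that monochromatic tight pairs exist even when one of the two sets is required to contain prescribed blocks. The blocks may be arbitrarily large.

**Theorem 3.2.** *For each $\gamma\in[c]$, let $\mathcal P_\gamma$ be a list of $2c$ subsets of $[R]$, called blocks. Suppose that the $2c^2$ blocks are pairwise disjoint and that each is a union of at most $t$ intervals of $\prec$. Empty blocks are allowed.*

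*Then for every coloring $\chi:\mathcal I(\prec)\to[c]$ there is a tight pair $X,X'$ such that $\chi(X)=\chi(X')$ and $X$ contains a block from $\mathcal P_\gamma$ for every $\gamma\in[c]$.*

In the proof we may assume that $\prec$ is the usual order on $[R]$.

### 3.1 An odd map to the cube

Let
$$S=\Big\{p\in\mathbb R^c:\ \sum_{j=1}^c|p_j|=1\Big\}.$$
Radial projection identifies $S$ with $S^{c-1}$ and preserves antipodal pairs.

A point $p\in S$ cuts $[0,1]$ into consecutive closed pieces $J_1(p),\dots,J_c(p)$ of lengths $|p_1|,\dots,|p_c|$. There are $c-1$ *cut points*, not necessarily distinct. For a subinterval $I\subseteq[0,1]$ of positive length, define
$$m_j(I,p)=\mathrm{sign}(p_j)\,\frac{\mathrm{length}(I\cap J_j(p))}{\mathrm{length}(I)} .$$
This function is odd in $p$. It is also continuous, because the numerator is continuous and vanishes when $p_j=0$. Moreover $\sum_j|m_j(I,p)|=1$.

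We read the cuts against two grids.

**The labels.** For $a\in[R]$, put
$$\beta_a(p)=\sum_{j=1}^c m_j\!\left(\left[\tfrac{a-1}{R},\tfrac aR\right],p\right)\in[-1,1].$$
We have $|\beta_a(p)|=1$ unless a cut point lies strictly between $(a-1)/R$ and $a/R$. Hence:

**(B1)** At most $c-1$ labels $a$ have $|\beta_a(p)|<1$.

Also, $\beta_a(p)=1$ exactly when $[\frac{a-1}R,\frac aR]$ lies in the union of the pieces with $p_j>0$. This union has at most $c$ connected components. Hence:

**(B2)** The set $\{a:\beta_a(p)=1\}$ is a union of at most $c$ intervals.

**The lists.** For $\gamma,j\in[c]$, put
$$z_{\gamma,j}(p)=m_j\!\left(\left[\tfrac{\gamma-1}{c},\tfrac \gamma c\right],p\right).$$
The cut points and the points $1/c,\dots,(c-1)/c$ divide $[0,1]$ into at most $2c-1$ parts of positive length. Each pair $(\gamma,j)$ with $z_{\gamma,j}(p)\neq0$ corresponds to a different part. Together with $\sum_j|z_{\gamma,j}(p)|=1$, this gives:

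**(Z1)** At most $2c-1$ pairs $(\gamma,j)$ have $z_{\gamma,j}(p)\ne0$.

**(Z2)** For every $\gamma$ there is a $j$ with $|z_{\gamma,j}(p)|\ge1/c$.

Name the blocks of $\mathcal P_\gamma$ as $P_{\gamma,j,s}$, with $j\in[c]$ and $s\in\{-1,+1\}$. Write $\mathrm{clip}(y)=\min\{1,\max\{0,y\}\}$. If $P_{\gamma,j,s}=\{a_1<\dots<a_h\}$, define
$$\mu_{a_i}(p)=s\cdot\mathrm{sign}(z_{\gamma,j}(p))\cdot\mathrm{clip}\big(c\,h\,|z_{\gamma,j}(p)|-(i-1)\big).$$
For a label $a$ in no block, set $\mu_a(p)=0$. This is well defined because the blocks are disjoint. Each $\mu_a$ is odd. Each is continuous, since the last factor vanishes when $z_{\gamma,j}(p)=0$.

Call the block $P_{\gamma,j,s}$ *active* at $p$ if $z_{\gamma,j}(p)\ne0$. The formula gives:

**(M1)** On an inactive block, $\mu$ vanishes. On an active block, the labels with $\mu_a(p)\ne0$ form an initial segment of the block. On this segment $\mu$ has constant sign, and $|\mu_a(p)|=1$ except possibly at its last label.

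**(M2)** If $|z_{\gamma,j}(p)|\ge1/c$, then $\mu_a(p)=s\cdot\mathrm{sign}(z_{\gamma,j}(p))$ for all $a\in P_{\gamma,j,s}$.

Finally, we let the blocks override the signs $\beta_a$. Define $F:S\to[-1,1]^R$ by
$$F_a(p)=\mu_a(p)+\big(1-|\mu_a(p)|\big)\,\beta_a(p).$$
The map $F$ is continuous and satisfies $F(-p)=-F(p)$. To each point $p$ we associate the set
$$X(p)=\{a\in[R]:F_a(p)=1\}.$$

### 3.2 Proof of Theorem 3.2

We need three properties of the construction, each valid for all $p\in S$.

**Claim 3.3.** *The set $X(p)$ contains a block from $\mathcal P_\gamma$ for every $\gamma\in[c]$.*

*Proof.* Choose $j$ as in (Z2), and let $s=\mathrm{sign}(z_{\gamma,j}(p))$. By (M2), $\mu_a(p)=1$ on $P_{\gamma,j,s}$. Hence $F_a(p)=1$ on this block. ∎

**Claim 3.4.** *At most $3c$ labels $a$ have $|F_a(p)|<1$.*

*Proof.* Such a label has either $|\beta_a(p)|<1$ or $0<|\mu_a(p)|<1$. By (B1), at most $c-1$ labels are of the first kind.

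By (M1) and (M2), a label of the second kind lies in a block with $0<|z_{\gamma,j}(p)|<1/c$, and each such block has at most one. By (Z1) and (Z2), at most $(2c-1)-c$ pairs $(\gamma,j)$ satisfy this inequality. Each pair indexes two blocks. The total is therefore at most $3(c-1)$. ∎

**Claim 3.5.** *$X(p)\in\mathcal I(\prec)$.*

*Proof.* By (Z1), at most $4c$ blocks are active. An initial segment of a block is a union of at most $t$ intervals. By (M1), the set $M=\{a:\mu_a(p)\ne0\}$ is thus a union of at most $4ct$ intervals.

Outside $M$ we have $F_a(p)=\beta_a(p)$. Deleting one interval from a union of intervals increases their number by at most one. By (B2), $X(p)\setminus M$ is a union of at most $c+4ct$ intervals.

Now consider the part of $M$ inside one active block. If $\mu$ is negative there, then $F_a(p)\le1-2|\mu_a(p)|<1$, so this part is disjoint from $X(p)$. If $\mu$ is positive there, then all of this part lies in $X(p)$, except possibly its last label. In both cases, $X(p)\cap M$ meets the block in an initial segment. So $X(p)\cap M$ is a union of at most $4ct$ intervals.

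In total we have used at most $c+8ct=c+48c^2\le K$ intervals. ∎

*Proof of Theorem 3.2.* By Claim 3.5, each set $X(q)$ has a color. For $\gamma\in[c]$, let
$$O_\gamma=\big\{p\in S:\ \|F(p)-F(q)\|_\infty<1\text{ for some }q\in S\text{ with }\chi(X(q))=\gamma\big\}.$$
These sets are open because $F$ is continuous. They cover $S$, as we may take $q=p$. By Theorem 2.5, some $O_\gamma$ contains both $p$ and $-p$. Since $F$ is odd, there are $q,q'\in S$ with $\chi(X(q))=\chi(X(q'))=\gamma$ and
$$\|F(q)-F(p)\|_\infty<1,\qquad\|F(q')+F(p)\|_\infty<1 .$$

Let $a$ be a label and $s\in\{-1,+1\}$. If $F_a(q)=s$, then $sF_a(p)>0$. If $F_a(q')=s$, then $sF_a(p)<0$. So $F_a(q)$ and $F_a(q')$ cannot both equal $s$.

Put $X=X(q)$ and $X'=X(q')$. The case $s=+1$ shows that $X$ and $X'$ are disjoint. The case $s=-1$ shows that a label outside $X\cup X'$ has $|F_a(q)|<1$ or $|F_a(q')|<1$. By Claim 3.4, there are at most $6c=t$ such labels. Thus $X,X'$ is a monochromatic tight pair, and $X$ contains the required blocks by Claim 3.3. ∎

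## 4 Hardness of Coloring

In this section we prove Theorem 1.4 and deduce the other two theorems from it.

### 4.1 Reduction

Let $\mathcal L$ be a Label Cover instance. We first build a hypergraph $\mathcal H$ whose hyperedges have at most three vertices.

For each edge $e\in E$, order $[R]$ by the value of $\pi_e$, breaking ties by the usual order. Call this order $\prec_e$. Every fiber $\pi_e^{-1}(b)$ is an interval of $\prec_e$.

> **Vertices.** Each edge $e\in E$ has a cloud $C[e]=\{e\}\times\mathcal I(\prec_e)$. The vertex set of $\mathcal H$ is the union of the clouds.
>
> **Hyperedges.** Take any three edges of the form
> $$e=(u,v_0),\qquad f=(u,v),\qquad g=(u',v),$$
> not necessarily distinct. For $X,X'\in\mathcal I(\prec_e)$ and $Y\in\mathcal I(\prec_g)$, the set
> $$\{(e,X),\,(e,X'),\,(g,Y)\}$$
> is a hyperedge whenever
> $$X\cap X'=\emptyset\qquad\text{and}\qquad \pi_g^{-1}\Big(\pi_f\big([R]\setminus(X\cup X')\big)\Big)\subseteq Y. \tag{1}$$

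*Figure 1: The reduction from Label Cover.*

The hypergraph has at most $|E|\,R^{98c^2}$ vertices, and it can be written down in time polynomial in this bound.

### 4.2 Analysis

**Lemma 4.1** (Completeness). *If $\mathrm{val}(\mathcal L)=1$, then $\mathcal H$ is 2-colorable.*

*Proof.* Let $A$ satisfy every edge. For $e=(u,v_0)$, color the vertex $(e,X)$ red if $A(u)\in X$ and blue otherwise.

Consider a hyperedge as in Figure 1. Since $X$ and $X'$ are disjoint, its first two vertices are not both red. Suppose they are both blue. Then $A(u)\in[R]\setminus(X\cup X')$. As $f$ and $g$ are satisfied,
$$\pi_g(A(u'))=A(v)=\pi_f(A(u)).$$
By (1) we get $A(u')\in Y$, so the third vertex is red. ∎

**Lemma 4.2** (Soundness). *If $\mathcal H$ is $c$-colorable, then $\mathrm{val}(\mathcal L)\ge1/(72c^5)$.*

*Proof.* Fix a proper coloring $\chi$ of $\mathcal H$ with colors in $[c]$. We assign a short list of labels to every variable, and then show that the lists are consistent along every edge.

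**Lists on the left.** Say that a color $\gamma$ is *paired at* $u\in U$ if there are an edge $e$ incident to $u$ and a tight pair $X,X'\in\mathcal I(\prec_e)$ with $\chi(e,X)=\chi(e,X')=\gamma$. For each such $(u,\gamma)$, fix one choice of $e,X,X'$ and put
$$B(u,\gamma)=[R]\setminus(X\cup X').$$
Let $L(u)$ be the union of the sets $B(u,\gamma)$ over all colors paired at $u$. Then
$$|L(u)|\le ct=6c^2 .$$

**Lists on the right.** For $v\in V$ and $\gamma\in[c]$, define the family
$$\mathcal F(v,\gamma)=\big\{\pi_f(B(u,\gamma)):\ f=(u,v)\in E\text{ and }\gamma\text{ is paired at }u\big\}.$$
Each of its members has at most $t$ elements.

**Claim 4.3.** *Let $g=(u',v)\in E$ and $T\in\mathcal F(v,\gamma)$. If $Y\in\mathcal I(\prec_g)$ contains $\pi_g^{-1}(T)$, then $\chi(g,Y)\ne\gamma$.*

*Proof.* Write $T=\pi_f(B(u,\gamma))$ with $f=(u,v)$, and let $e,X,X'$ be the choice that defines $B(u,\gamma)$. Then (1) holds, so $\{(e,X),(e,X'),(g,Y)\}$ is a hyperedge. Its first two vertices have color $\gamma$, so the third does not. ∎

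For each $v\in V$, choose a longest sequence $(\gamma_1,T_1),(\gamma_2,T_2),\dots$ subject to three conditions:

- $T_i\in\mathcal F(v,\gamma_i)$ for every $i$;
- $T_i\cap T_{i'}=\emptyset$ whenever $i\ne i'$ (so the empty set may be repeated);
- each color occurs at most $2c$ times.

Let $L(v)=\bigcup_iT_i$. Then
$$|L(v)|\le c\cdot2c\cdot t=12c^3 .$$
Say that $\gamma$ is *blocked at* $v$ if it occurs exactly $2c$ times in the sequence.

If $\gamma$ is not blocked at $v$, then every $T\in\mathcal F(v,\gamma)$ intersects $L(v)$. Otherwise we could append $(\gamma,T)$ to the sequence.

**Claim 4.4.** *For every edge $g=(u,v)$, some color is paired at $u$ and not blocked at $v$.*

*Proof.* We apply Theorem 3.2 to the order $\prec_g$ and the coloring $X\mapsto\chi(g,X)$.

For a color $\gamma$ blocked at $v$, let $\mathcal P_\gamma$ consist of the $2c$ sets $\pi_g^{-1}(T_i)$ with $\gamma_i=\gamma$. For any other color, let $\mathcal P_\gamma$ consist of $2c$ empty blocks. The blocks are pairwise disjoint because the sets $T_i$ are. Each block is a union of at most $t$ fibers of $\pi_g$, and hence of at most $t$ intervals of $\prec_g$.

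The theorem gives a tight pair $X,X'\in\mathcal I(\prec_g)$ with a common color $\gamma^\star$. In particular, $\gamma^\star$ is paired at $u$. For every blocked color $\gamma$, the set $X$ contains $\pi_g^{-1}(T)$ for some $T\in\mathcal F(v,\gamma)$. Claim 4.3 then gives $\gamma^\star\ne\gamma$. So $\gamma^\star$ is not blocked at $v$. ∎

**Labeling.** Give each variable an independent, uniformly random label from its list, or an arbitrary label if its list is empty.

Consider an edge $g=(u,v)$, and let $\gamma^\star$ be the color given by Claim 4.4. The set $\pi_g(B(u,\gamma^\star))$ belongs to $\mathcal F(v,\gamma^\star)$. Since $\gamma^\star$ is not blocked at $v$, this set intersects $L(v)$. Hence some $a\in L(u)$ has $\pi_g(a)\in L(v)$, and $g$ is satisfied with probability at least
$$\frac1{|L(u)|\,|L(v)|}\ge\frac1{72c^5}.$$
This holds for every edge, so some labeling satisfies at least this fraction of the edges. ∎

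*Proof of Theorem 1.4.* Apply Lemma A.1 from the appendix to $\mathcal H$. This gives a $k$-uniform hypergraph with at most $kc$ times as many vertices. The two assertions follow from Lemmas 4.1 and 4.2. ∎

### 4.3 Setting the parameters

*Proof of Theorem 1.2.* Take a 3SAT formula of size $n$. We may assume that $n$ is large. Apply Corollary 2.4 with the given $\epsilon$, and then Theorem 1.4 with
$$c=\big\lceil(\log n)^{(1-\epsilon)/2}\big\rceil .$$
We have $c^2\log R=O(\log n)$. So the resulting hypergraph $H$ has $N\le n^{O(1)}$ vertices and is constructed in polynomial time.

If the formula is satisfiable, then $H$ is 2-colorable. If it is not, then
$$\mathrm{val}(\mathcal L)\le(\log n)^{-3}<\frac1{72c^5},$$
because $c^5=O((\log n)^{5/2})$. Hence $H$ is not $c$-colorable. Finally, $\log N=O(\log n)$ gives $(\log N)^{1/2-\epsilon}\le c$ for large $n$. ∎

*Proof of Theorem 1.3.* Let $a$ be the constant in Theorem 2.2, and set
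$$c=\big\lceil(\log n)^{1/(5a+3)}\big\rceil,\qquad\delta=\frac1{73c^5}.$$
For large $n$, this $\delta$ is in the range allowed by Theorem 2.2. The resulting Label Cover instance satisfies
$$c^2\log R\le c^2(73c^5)^a=o(\log n).$$
Theorem 1.4 therefore produces, in polynomial time, a hypergraph with $N\le n^{1+o(1)}$ vertices. It is 2-colorable if the formula is satisfiable, and not $c$-colorable otherwise.

With $\alpha=1/(5a+4)$ we have $(\log N)^\alpha\le c$ for large $n$. An algorithm for $\mathrm{Coloring}(k,(\log N)^\alpha)$ with running time $2^{O(N^{1-\eta})}$, where $0<\eta<1$, would thus decide formulas of size $n$ in time $2^{O(n^{1-\eta/2})}$. By the sparsification lemma [IPZ01], this contradicts ETH. ∎

## 5 Concluding Remarks

We have shown that coloring a 2-colorable 3-uniform hypergraph with $(\log N)^{1/2-\epsilon}$ colors is **NP**-hard. This is still far from the polynomial number of colors used by known algorithms.

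The exponent $1/2$ comes from the value $K=\Theta(c^2)$ in Theorem 3.2. A set $X(p)$ holds a block for each of up to $c$ colors, and each block consists of up to $6c$ intervals. A gadget with the same property and only $R^{c^{1+o(1)}}$ sets would raise the exponent to $1-\epsilon$. We do not know whether one exists.

It would also be interesting to obtain hardness for a superlogarithmic number of colors when $k=3$. The clouds used here have size exponential in $c$, so this would require a different gadget.

## Appendix A: Making the Hypergraph Uniform

**Lemma A.1.** *Let $k\ge3$ and $c\ge2$, and let $\mathcal H$ be a hypergraph on a vertex set $W$ whose hyperedges are nonempty and have at most three vertices. For fixed $k$, one can construct in time polynomial in $c$ and $|W|$ a $k$-uniform hypergraph $H$ with at most $kc|W|$ vertices such that:*

1. *if $\mathcal H$ is 2-colorable, then so is $H$;*
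2. *if $H$ is $c$-colorable, then so is $\mathcal H$.*

*Proof.* Replace each $w\in W$ by $(k-1)c+1$ copies. A set of $k$ distinct copies is a hyperedge of $H$ if it includes a copy of each vertex of some hyperedge of $\mathcal H$.

Given a proper 2-coloring of $\mathcal H$, give each copy the color of its original. This is a proper 2-coloring of $H$.

Conversely, take a proper $c$-coloring of $H$. Give each $w\in W$ a color that appears on at least $k$ of its copies. Suppose that some hyperedge of $\mathcal H$ is monochromatic, with color $\gamma$. It has between one and three vertices, so we can choose $k$ distinct copies of color $\gamma$ that include a copy of each of them. These copies form a monochromatic hyperedge of $H$, a contradiction. ∎
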